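# Non-uniqueness for the Zakharov–Kuznetsov equation on a periodic strip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Cauchy problem for the Zakharov–Kuznetsov equation on $\mathbb R\times\mathbb T$ has more than one solution for a dense set of data in $L^2$, and in $H^s$ for every $s<3/10$. The solutions are classical, conserve mass, and are strong limits of global smooth solutions. Hence the solution map has no continuous extension to any open subset of these spaces.

## 1. Introduction

We consider real solutions of
$$u_t+\partial_x(\Delta u+u^2)=0,\qquad (x,y)\in\Sigma=\mathbb R\times(\mathbb R/2\pi\mathbb Z).\tag{1}$$
The function $2u$ solves the equation with the usual nonlinearity $uu_x$. Other widths follow by scaling.

**Known results.** For $(1+x_+)^\alpha u_0\in L^2$, $\alpha\ge0$, Baykova and Faminskii [BF] constructed global weak solutions on a strip under periodic, Dirichlet or Neumann conditions. These lie in a class $X^\alpha$ defined by the weighted $L^2$ bound and Kato's local gain of one derivative. Faminskii [F] added degenerate damping in the Dirichlet case. The uniqueness theorems in these papers need parabolic damping, or a weight and one more derivative.

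On $\Sigma$, well-posedness in $H^s$ was proved for $s>3/2$ by Linares, Pastor and Saut [LPS], for $s\ge1$ (globally) by Molinet and Pilod [MP], and for $s>9/10$ by Osawa [O]. The best results I know are the following.

- Cao-Labora [C] proved local well-posedness for $s>3/4$ and showed that the solution map is not $C^2$ for $s<3/4$.
- Nowicki-Koth [N] proved global well-posedness for $s>11/13$.
- On $\mathbb R^2$, Kinoshita [Ki] proved global well-posedness in $L^2$.

Failure of $C^2$ regularity only rules out a proof by iteration. It leaves open whether the weak solutions are unique, and whether (1) is well posed in $L^2(\Sigma)$, one full derivative above scaling. We answer both questions negatively.

**Theorem 1.** *Let $0\le s<3/10$, $T>0$ and $m\ge5$. For a dense set of $u_0\in H^s(\Sigma)$, all of class $C^\infty$, equation (1) has two different solutions in $C([0,T];H^s)$ with initial value $u_0$. Each of them*

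1. *is a limit in $C([0,T];H^s)$ of global smooth solutions with Schwartz data, and hence conserves the $L^2$ norm;*
2. *belongs to $C([0,T];H^m(\{x<a\}))$ for every $a$, and hence is a classical solution;*
3. *belongs to the class $X^\alpha$ of [BF] for some $\alpha>0$.*

*Consequently, for every real $s<3/10$, the solution map on Schwartz data has no continuous extension from a nonempty open subset of $H^s$ to $\mathcal D'((0,T)\times\Sigma)$.*

Non-uniqueness is known for rough generalized solutions of other dispersive equations [Ch, X1, X2]. Here neither local regularity nor approximation by smooth solutions selects a solution. The Dirichlet problem and the range $3/10\le s\le3/4$ are not settled by this paper.

**Idea of the proof.** The frequencies $(n,\pm n)$ and $(0,2n)$ are resonant and have the same group velocity in $x$. This triad appears in [O], where it produces the exponent $3/4$. Its envelopes satisfy a matrix long-wave–short-wave system of Yajima–Oikawa type [YO].

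We give an explicit long wave that traps two short waves of equal energy. The resulting configuration, the *amplifier*, can have $L^2$ norm $n^{-s}$ and instability rate $n^{1/2-5s/3}$. We place amplifiers of increasing frequency farther and farther to the right. A very small and very fast wave, the *messenger*, carries the output of each amplifier to the next one on its left. An arbitrarily small change far away then has an effect of fixed size.

The picture of errors cascading from arbitrarily small scales goes back to Lorenz [L]. An inverse cascade also underlies the Navier–Stokes construction of Coiculescu and Palasek [CP].

**Conventions.** The measure in $y$ is normalized, $\|\cdot\|$ is the $L^2$ norm, and $\langle\cdot,\cdot\rangle$ is the real inner product. Frequencies are $\zeta=(\xi,k)$, and $\hat g(\xi,k)=\int e^{-i(\xi x+ky)}g$. A function solves an equation *up to $f$* if it solves it with right side $f$. The cutoff $\chi\in C_c^\infty(-2,2)$ is even and equals $1$ on $[-1,1]$. Schwartz data give global solutions in $C_tH^\infty$, depending continuously on the data [MP].

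## 2. Two tools

For a real cubic polynomial $\omega$ we have the smoothing estimate of Kenig–Ponce–Vega type [KPV]
$$\Big\|\int_{-\infty}^te^{i(t-t')\omega(D_x)}\omega'(D_x)F(t')\,dt'\Big\|_{L^\infty_xL^2_t}\le3\|F\|_{L^1_xL^2_t}.\tag{2}$$
Indeed, after a Fourier–Laplace transform in $t$, the multiplier is, up to a unimodular factor, $\omega'(\xi)/(\omega(\xi)-\Omega)=\sum_{i=1}^3(\xi-\xi^{(i)})^{-1}$. The roots $\xi^{(i)}$ are nonreal, so its kernel is bounded by $3$.

For $E\subset\mathbb R$, call $g$ *$(N,E,\eta)$-confined* if
$$\|g\|_{H^1}\le N,\qquad \|P_{>N}g\|_{H^1}\le\eta,\qquad \|g\|_{L^2(\operatorname{dist}(x,E)>N)}\le\eta .$$

**Lemma 2.** *There is an absolute constant $C_0$ with the following property. Let $q\geq1$, $N\ge N_0(q,T)$ and $N^{-q}\le\eta\le1$. Let $u\in C_tH^\infty$ solve (1) up to $f$ on an interval of length at most $T$, with $\|f\|_{L^\infty H^1}\le\eta$. If $u$ is initially $(N,E,\eta)$-confined, then it is $(N^{C_0},E,N^{C_0}\eta)$-confined throughout.*

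*Proof.* All exponents $C$ in this proof are absolute. The mass and energy identities give $\|u\|\le2N$ and $\|u\|_{H^1}\le N^C$.

For the frequency tail we use the Bourgain–Staffilani method [S] and two estimates in the Bourgain spaces of (1). There are $s_0\in(9/10,1)$ and a small $\delta_0>0$ such that, with $b=\frac12+\delta_0$,
$$\|\partial_x(uv)\|_{X^{s_0,-1/2+2\delta_0}}\lesssim\|u\|_{X^{s_0,b}}\|v\|_{X^{s_0,b}}\tag{3}$$
by [O, Proposition 3.1]. For dyadic pieces with $L'\ll L$, [MP, Proposition 3.6] gives
$$\|u_{L'}v_L\|_{L^2_{t,x,y}}\lesssim L'^{1/2}L^{-1}\|u_{L'}\|_{X^{0,b}}\|v_L\|_{X^{0,b}}.\tag{4}$$

Let $\mathsf m$ be the multiplier $\langle\zeta\rangle^{q+1}\langle\zeta/\Lambda\rangle^{-q}$, and put $S=\sup_t\|\mathsf mu\|+\Lambda^q\eta$. The symbol $\mathsf m\langle\zeta\rangle^{-s_0}$ is increasing and doubling, so (3) implies
$$\|\mathsf m\partial_x(u^2)\|_{X^{0,-1/2+2\delta_0}}\lesssim_q\|u\|_{X^{1,b}}\|\mathsf mu\|_{X^{0,b}}.$$
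Thus $\|u\|_{X^{1,b}}\le N^C$ and $\|\mathsf mu\|_{X^{0,b}}\lesssim S$ on intervals of length $N^{-C}$.

The increment of $\|\mathsf mu\|^2$ on such an interval is, apart from the forcing, a trilinear form with symbol $\sum_{i=1}^3\xi_i\mathsf m(\zeta_i)^2$. For frequencies $L,L,L'$ with $L'\ll L$, this symbol is $O_q(L'\mathsf m(L)^2)$, and we use (4). For comparable frequencies we use (3). The form is therefore at most
$$C_q\|u\|_{X^{1,b}}\|\mathsf mu\|_{X^{0,b}}\|\mathsf mu\|_{X^{s_0-1,b}}.$$
Split the last factor at a frequency $\Lambda_0\ge N$ and sum over the intervals. This gives
$$S^2\le N^C\big(\Lambda_0^{s_0-1}S+\Lambda_0^q+\Lambda^q\eta\big)S.$$
Choose $\Lambda_0=N^C$ to absorb the first term, and take $\Lambda=N\Lambda_0$. Then $\|P_{>\Lambda}u\|_{H^1}\le N^C\eta$.

Now put $\ell=N\Lambda^2$ and take a smooth weight $\varrho(x)\sim\min(1,\eta e^{\operatorname{dist}(x,E)/\ell})$ with derivatives $O(\varrho/\ell)$. The local mass identity and $\int\varrho^2|u|^3\lesssim\|u\|\|\varrho u\|_{H^1}^2$ give
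$$\tfrac d{dt}\|\varrho u\|^2\lesssim\Lambda^{-2}\big(\|\varrho\nabla u\|^2+\|\varrho u\|^2\big)+\eta\|\varrho u\|.$$
The kernel of a smooth projection $P_{\le\Lambda}$ is $O(\Lambda^{-\infty})$ beyond unit distance. Hence $\|\varrho\nabla u\|\lesssim\Lambda\|\varrho u\|+N^C\eta$, and Gronwall's inequality gives $\|\varrho u\|\le N^C\eta$. Since $\varrho\sim1$ beyond distance $q\ell\log N$ from $E$, the lemma follows. ∎

## 3. The amplifier

Fix $\nu\in(7/6,6/5)$ with $s<s_*:=\frac32(\nu-1)$. For a large integer $n$, the substitution
$$u=n^2\mathbf u\big(n^3t,\ n(x-x_0+4n^2t),\ ny\big)\tag{5}$$
turns (1) into
$$\mathbf u_t+\partial_x(\Delta\mathbf u+4\mathbf u+\mathbf u^2)=0,\qquad y\in\mathbb R/2\pi n\mathbb Z.\tag{6}$$
We work in these variables in this section, so $k\in n^{-1}\mathbb Z$. Put
$$h=n^{-\nu},\quad \varepsilon=h^{1/2},\quad\gamma=h^{5/2},\quad c=\tfrac1{100},\quad\delta=h^{3-c},\quad \tau_*=\log^2n,\quad T_*=\tau_*/\gamma,$$
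$$X=hx,\qquad D=-i\partial_X,\qquad\tau=\gamma t,\qquad\theta=x-(2+3h^2)t.$$
The symbols $\lessapprox$ and $\tilde O$ allow a fixed power of $\log n$.

Let $\pi_l$ be the projection onto $k=\pm l$. Vectors denoted $A,a\in\mathbb C^2$ stand for functions $A_1\cos y+A_2\sin y$. Vectors denoted $B,b\in\mathbb R^2$ stand for functions $B_1\cos2y+B_2\sin2y$. Then $2\pi_1(BA)=\mathcal M(B)A$ and $2\pi_2\operatorname{Re}(A\bar a)=\mathcal Q(A,a)$, where
$$\mathcal M(B)=\begin{pmatrix}B_1&B_2\\B_2&-B_1\end{pmatrix},\qquad \mathcal Q(A,a)=\operatorname{Re}\big(A_1\bar a_1-A_2\bar a_2,\ A_1\bar a_2+A_2\bar a_1\big).$$
For the ansatz $h^2(B+2\operatorname{Re}e^{i\theta}A)$, the corresponding harmonics of (6) are
$$\varepsilon A_\tau=i(3+3D^2+\varepsilon^2D^3)A-i(1+\varepsilon^2D)\mathcal M(B)A,\qquad B_\tau=-\varepsilon\partial_X\big(B_{XX}+\mathcal Q(A,A)\big).\tag{7}$$

### 3.1. A double eigenvalue and its instability

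**Lemma 3.** *There is a Schwartz function $\beta:\mathbb R\to\mathbb R^2$ such that $H=3(1-\partial_X^2)-\mathcal M(\beta)$ has a two-dimensional kernel with a real orthonormal basis $\varphi_1,\varphi_2$. The functions $q_{il}=\mathcal Q(\varphi_i,\varphi_l)$ satisfy:*

- *(a) $\langle q_{11},q_{22}'\rangle=\langle\beta''',q_{11}\rangle=\langle\beta''',q_{22}\rangle=0$;*
- *(b) the numbers $\mu_i=\langle q_{ii},q_{12}'\rangle$ satisfy $\mu_1<0<\mu_2$;*
- *(c) $\int(q_{11}-q_{22})$ and $\int q_{12}$ form a basis of $\mathbb R^2$;*
- *(d) as functions into $\mathbb R^2=\mathbb C$, $q_{11},q_{12},q_{22}$ are linearly independent over $\mathbb C$.*

*Proof.* In this proof identify $\mathbb R^2$ with $\mathbb C$. For real vectors, $\mathcal M(B)\varphi=B\bar\varphi$ and $\mathcal Q(\varphi,\psi)=\varphi\psi$. Put
$$F=\operatorname{sech}X,\quad\vartheta=\arctan\sinh X,\quad e_k=e^{ik\vartheta},\quad k_\pm=\sqrt{11}\pm3,\quad\kappa=k_-/\sqrt2=\sqrt2/k_+,$$
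$$\varphi=F(e_{k_-}+\kappa e_{k_+}),\qquad\psi=iF(e_{k_-}-\kappa e_{k_+}),\qquad\beta=3\sqrt2\,e_{k_-+k_+}\big(2\sqrt{11}F^2-3iF'\big).$$
Since $\vartheta'=F=\cos\vartheta$, $F''=F-2F^3$ and $k_-k_+=2$,
$$(1-\partial_X^2)(Fe_{k_\pm})=k_\pm Fe_{k_\pm}\big(2\sqrt{11}F^2-3iF'\big).$$
Hence $H\varphi=H\psi=0$. The solutions of this ODE that decay at $+\infty$ form a two-dimensional space, so $\varphi,\psi$ span the kernel.

Under $f(X)\mapsto\overline{f(-X)}$, the functions $\beta,\varphi$ are even and $\psi$ is odd. Differentiation reverses parity, and opposite parities are orthogonal. This gives $\varphi\perp\psi$. Let $\varphi_1,\varphi_2$ be their normalizations. Then (a) also follows from parity.

Next,
$$\int F^2e_{-k}(F^2e_l)'\,dX=\frac{i(k+l)}2\int_{-\pi/2}^{\pi/2}\cos^4\vartheta\,e^{i(l-k)\vartheta}d\vartheta,$$
which vanishes for $l-k=\pm6,\pm12$. Expanding the products gives
$$\langle\varphi^2,(\varphi\psi)'\rangle=-\tfrac{3\pi}4k_-(1-\kappa^2)=-\langle\psi^2,(\varphi\psi)'\rangle,$$
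which proves (b).

Since $2\kappa+\kappa^2<\frac12<\cos(2k_-\vartheta)$, we have pointwise $\operatorname{Re}\varphi^2>0>\operatorname{Re}\psi^2$ and $\operatorname{Im}\varphi\psi>0$. By parity the first integral in (c) is real and the second is imaginary, so (c) holds. Finally, $\psi/\varphi$ is continuous and nonconstant, which gives (d). ∎

Let $\mathbb P$ be the orthogonal projection onto $\ker H$ in $L^2(\mathbb R;\mathbb C^2)$. On the complement, $H$ is invertible and its inverse preserves the Schwartz class. The matrix of $\mathbb P\mathcal M(b)\mathbb P$ is $p_{il}=\langle b,q_{il}\rangle$.

By (b) we can choose $c_1>0>c_2$ with $c_1^2\mu_1+c_2^2\mu_2=\langle\beta''',q_{12}\rangle$. Set
$$A^0=c_1\varphi_1+ic_2\varphi_2,\qquad B^1=-\tau\,(\beta''+c_1^2q_{11}+c_2^2q_{22})'.$$
This choice and (a) give
$$\mathbb P\mathcal M(B^1)\mathbb P=0.\tag{8}$$

Perturbations will be governed by the *reduced system*
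$$a_\tau=-i\mathbb P\mathcal M(b)A^0,\qquad b_\tau=-2\mathcal Q(A^0,a)',\qquad a=\alpha_1\varphi_1+\alpha_2\varphi_2.\tag{9}$$
Here $2\mathcal Q(A^0,a)=S_1q_{11}+S_2q_{22}+S_3q_{12}$, with
$$S_1=2c_1\operatorname{Re}\alpha_1,\qquad S_2=2c_2\operatorname{Im}\alpha_2,\qquad S_3=2(c_1\operatorname{Re}\alpha_2+c_2\operatorname{Im}\alpha_1).$$
From (9),
$$\dot\alpha_1=-ic_1p_{11}+c_2p_{12},\quad\dot\alpha_2=-ic_1p_{12}+c_2p_{22},\quad\dot p_{ii}=-\mu_iS_3,\quad\dot p_{12}=\mu_1S_1+\mu_2S_2.\tag{10}$$
Put $\mu=\mu_1-\mu_2$, $\Gamma=(2c_1c_2\mu)^{1/2}>0$, and
$$\mathbf p=(p_{11}-p_{22},\,p_{12}),\qquad\mathbf q=(-\mu S_3,\ \mu_1S_1+\mu_2S_2),\qquad\mathsf Y=\mathbf q+\Gamma\mathbf p .$$
Then $\dot{\mathbf p}=\mathbf q$ and $\dot{\mathbf q}=\Gamma^2\mathbf p$. Thus $\dot{\mathsf Y}=\Gamma\mathsf Y$, while $\mathbf q-\Gamma\mathbf p$ decays. Also $S_1+S_2$ is constant, and
$$\partial_\tau\big(b-2\Gamma\,\mathbf p\cdot\mathbf g\big)=\frac{S_1+S_2}{\mu}(\mu_2q_{11}-\mu_1q_{22})',\qquad \mathbf g=(g_1,g_2):=\frac{(q_{12}',\ q_{22}'-q_{11}')}{2\Gamma\mu}.\tag{11}$$
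By (d), $g_1$ and $g_2$ are linearly independent over $\mathbb C$.

As in Grenier's method [G], we next construct an approximate solution of high order.

**Lemma 4.** *There is a real function $U=h^2(B+2\operatorname{Re}e^{i\theta}A)+h^4Z$ that solves (6) on $[0,T_*]$ up to $\tilde O(h^{11/2})$, in every fixed $H^k$ and in the norm*
$$\|v\|_*=\|\mathcal J^{-1/2}v\|,\qquad\mathcal J=(h^2-\partial_x^2)^{1/2}.$$
*Here $A=A^0+\tilde O(\varepsilon)$, $B=\beta+\varepsilon B^1+\tilde O(\varepsilon^2)$, and $Z$ is a trigonometric polynomial in $(\theta,y)$ with coefficients $\tilde O(1)$. These bounds hold in every Schwartz seminorm in $X$.*

*Proof.* Insert $A=\sum\varepsilon^lA^l$ and $B=\beta+\sum_{l\ge1}\varepsilon^lB^l$ into (7). At order $\varepsilon$ we need $HA^1=\mathcal M(B^1)A^0$, which is solvable by (8).

At order $\varepsilon^{l+1}$ the function $(1-\mathbb P)A^l$ is known. By (8), the solvability condition for $A^{l+1}$ and the equation for $B^{l+1}$ form system (9) for $(\mathbb PA^l,B^{l+1})$, with known forcing that is polynomial in $\tau$. The constant coefficient system (10) with polynomial forcing has a polynomial solution. By (d) we can choose a Schwartz function $B^{l+1}(0)$ with the required $p_{il}(0)$. So all coefficients are polynomial in $\tau$ and Schwartz in $X$. Stop at order $10$.

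The other quadratic terms are $h^4\partial_x(e^{i(l\theta+ky)}z_{lk})$ with
$$(|l|,|k|)\in\{(0,0),(0,4),(1,3),(2,0),(2,2)\}.\tag{12}$$
For $l\ne0$, the linear part of (6) acts on such a harmonic as $il(2-l^2-k^2)+O(h)$, and the leading constant is nonzero. Two terms of a Neumann series give a corrector that leaves an error of amplitude $\tilde O(h^6)$, concentrated near $\xi=l$. For $l=0$, the corrector $-z_{0k}/(4-k^2)$ leaves amplitude $\tilde O(h^{13/2})$.

Both errors are $\tilde O(h^{11/2})$ in the stated norms. So are the new products involving $h^4Z$, since $\|\partial_xF\|_*\lesssim\|F\|_{H^1}$. ∎

### 3.2. The full linearized equation

Fix an even integer $r\ge1000$ and put $|||v|||=\|v\|_*+h^2\|v\|_{H^r}$. To a real function $v$ associate
$$a=h^{-1/2}e^{-i\theta}\pi_1v,\qquad b=h^{-1}\pi_2v,$$
viewed as functions of $X$. Their $H_X^{-1/2}$ norms are $O(\|v\|_*)$. Let $\mathsf Y=\mathsf Y_t[v]\in\mathbb R^2$ be computed from $(\mathbb Pa,b)$.

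Call a smooth coefficient $V=2U+W$ *admissible* if $\|W\|_{L^\infty H^{r+3}}\le2h^{3-2c}$. The Sobolev embedding costs $n^{1/2}\le h^{-3/7}$, so in that case
$$\|W\|_{W^{r+1,\infty}}\lesssim\gamma h^{1/20}.\tag{13}$$

**Proposition 5.** *Let $V$ be admissible, and let $v_t+\partial_x(\Delta v+4v+Vv)=f$ on $[t_0,t_1]\subset[0,T_*]$. Put*
$$\mathcal F=T_*\sup|||f|||,\qquad\mathcal D=|||v(t_0)|||+\mathcal F,\qquad\mathcal N=\sup|||v|||+\mathcal F.$$
*Then:*

- *(i) $\mathcal N\lessapprox\mathcal D+\sup|\mathsf Y|$;*
- *(ii) $\mathsf Y(\tau)=\mathsf Y(\tau_0)+\Gamma\int_{\tau_0}^\tau\mathsf Y+\tilde O(h^c\mathcal N+\mathcal F)$;*
- *(iii) $\langle b-\mathsf Y\cdot\mathbf g,g\rangle=\tilde O(h^c\mathcal N+\mathcal D)$ for every fixed Schwartz function $g(X)$.*

*Proof.* **Step 1: Sobolev norms.** Put $\rho=\langle X\rangle^{-1}$. Perform the $H^k$ energy estimate with Kato's weight $\pi+\arctan X$ [Ka].

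Dispersion gives the favorable terms $h\|\rho\nabla\partial^\alpha v\|^2$, $|\alpha|\le k$. The other linear terms and the terms containing $U$ are $O(h)\|\rho v\|_{H^k}^2$. Interpolation between $H^{k+1}$ and $H^{-k}$ absorbs them at the cost of $C\|v\|^2_{H^{-k}}$. For $k\le r$, the terms containing $W$ are $O(\gamma h^{1/20})\|v\|_{H^k}^2$ by (13). Therefore
$$\sup\|v\|_{H^k}\lesssim\|v(t_0)\|_{H^k}+T_*^{1/2}\sup\|v\|_{H^{-k}}+T_*\sup\|f\|_{H^k}.\tag{14}$$
If $W=v$, the usual tame commutator estimate gives (14) for every fixed $k$. With a decreasing weight, (14) for $k\le r$ also holds backward in time for the adjoint equation.

Thus $\mathcal N\lesssim\mathcal D+\sup\|v\|_*$. Interpolation gives $\|v\|_{H^1}\lesssim h^{-3/r}\mathcal N$. We may therefore replace $V$ by
$$V_0=V_B+V_A=2h^2B+4h^2\operatorname{Re}e^{i\theta}A$$
and $f$ by $\tilde f=f-\partial_x((V-V_0)v)$, where
$$T_*\sup\|\tilde f\|_*\lesssim\mathcal F+h^c\mathcal N.\tag{15}$$

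**Step 2: fast waves.** Decompose $w=\mathcal J^{-1/2}v=\sum w_\zeta$ over $\zeta\in h\mathbb Z\times n^{-1}\mathbb Z$. Each piece has a single $y$-frequency and is smoothly localized in $x$-frequency at scale $h$. Put
$$\ell_\zeta=\|\rho w_\zeta\|_{L^2_{t,x,y}},\qquad\mathsf s(\zeta)=|3\xi^2+k^2-4|,\qquad\bar h=h^{1-2c}.$$
Then $\sum\ell_\zeta^2\lesssim T_*\mathcal N^2$. Call $\zeta$ *fast* if $\mathsf s(\zeta)\ge\bar h$, and *slow* otherwise.

Multipliers that are smooth at scale $h$ act boundedly on each piece with the weights $\rho^{\pm1}$. Since $A$ and $B$ are Schwartz, multiplication by $V_0$ couples $\zeta'$ to $\zeta$ with norm $\tilde O(h^2\langle d\rangle^{-10})$, from weight $\rho$ to weight $\rho^{-1}$. Here
$$\zeta-\zeta'=\zeta_0+(hd,0),$$
with $\zeta_0=(0,\pm2)$ for $V_B$ and $\zeta_0=(\pm1,\pm1)$ for $V_A$.

On a fast piece the group speed is comparable to $\mathsf s(\zeta)$. By Plancherel's theorem in $t$, the free flow maps $L^2$ to $L^\infty_xL^2_t$ with norm $O(\mathsf s^{-1/2})$. Apply this to the data and to $\tilde f$, and apply (2) to the potential term. Since $\|\rho\|^2\sim h^{-1}$,
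$$\mathsf s^{1/2}\ell_\zeta\lessapprox h^{-1/2}\big(\|w_\zeta(t_0)\|+\|(\mathcal J^{-1/2}\tilde f)_\zeta\|_{L^1L^2}\big)+h\langle\xi\rangle\mathsf s^{-1/2}\sum_{\zeta_0,\zeta'}\langle d\rangle^{-9}\ell_{\zeta'}.$$
As $\langle\xi\rangle\mathsf s^{-1/2}\lesssim\bar h^{-1/2}$, we obtain
$$\mathcal S:=\Big(\sum_{\zeta\text{ fast}}\mathsf s(\zeta)\ell_\zeta^2\Big)^{1/2}\lessapprox h^{c-3/4}\mathcal N.\tag{16}$$

**Step 3: envelope equations.** Applying $\pi_1$ and $\pi_2$ to the equation gives
$$a_\tau=i\varepsilon^{-1}Ha-i\mathcal M(b)A^0-i\mathcal M(B^1)a+r_a,\qquad b_\tau=-2\mathcal Q(A^0,a)'+r_b,\tag{17}$$
with $r_a,r_b=\tilde O(h^c\mathcal N+\mathcal F)$ in $L^2_\tau H_X^{-4}$. There are three kinds of remainder to check.

- The omitted terms of the linearization of (7) are $\tilde O(\varepsilon\mathcal N)$.
- The forcing is covered by (15).
- The other products with $V_0$ are, up to one $X$-derivative, $O(h^{-1})$ times a Schwartz function of $X$ times a mode of $v$ demodulated at one of the points (12). Within distance $1/10$ of those points, $\mathsf s\sim1$. These frequencies contribute $\tilde O(h^{-1}(\gamma h)^{1/2}\mathcal S)=\tilde O(h^c\mathcal N)$. More distant frequencies contribute $\tilde O(h\mathcal N)$, because of the negative Sobolev norm.

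For $G(\tau)\perp\ker H$, test the first equation against $H^{-1}G$ and integrate by parts in $\tau$. This gives
$$\Big|\int\langle a,G\rangle\,d\tau\Big|\lessapprox\varepsilon\mathcal N\sup\big(\|G\|_{H^2}+\|G_\tau\|_{H^2}\big).\tag{18}$$
By (8) and (18), the pair $(\mathbb Pa,b)$ satisfies the time-integrated system (9), tested against any fixed Schwartz function, with errors $\tilde O(h^c\mathcal N+\mathcal F)$.

This proves (ii). It also bounds $\mathbf q-\Gamma\mathbf p$ and $S_1+S_2$ by $\tilde O(h^c\mathcal N+\mathcal D)$, so (11) gives (iii). We now control $S_3$ and $p_{12}$. Integrating (10), first for $p_{ii}$ and then for $\alpha_i$, yields
$$\sup\|\mathbb Pa\|\lessapprox\mathcal D+\sup|\mathsf Y|+h^c\mathcal N.\tag{19}$$

**Step 4: energy.** With $\mathcal H=\partial_x\mathcal J^{-1}$,
$$\tfrac12\tfrac d{dt}\|v\|_*^2=\langle V_0v,\mathcal Hv\rangle+\langle\tilde f,\mathcal J^{-1}v\rangle.$$
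Write $\mathcal J,\mathcal J'$ for the symbol at $\xi,\xi'$. Comparing the unit vectors along $(\xi,h)$ and $(\xi',h)$ gives
$$|\xi/\mathcal J-\xi'/\mathcal J'|\,(\mathcal J\mathcal J')^{1/2}\le|\xi-\xi'|.$$
After symmetrization, the time integral of the $V_B$ term is therefore $\tilde O(T_*h^3\mathcal N^2)=\tilde O(\varepsilon\mathcal N^2)$.

For $V_A$, a pair $\zeta,\zeta'$ contributes $\tilde O\big(h^2\langle d\rangle^{-10}(\mathcal J\mathcal J')^{1/2}\ell_\zeta\ell_{\zeta'}\big)$. The ellipse $3\xi^2+k^2=4$ meets its translate by $(1,1)$ only at $(0,2)$ and $(1,-1)$, and it does so transversally. By symmetry, whenever $\zeta-\zeta'=(\pm1,\pm1)$,
$$|\xi\xi'|+\operatorname{dist}\big(\{\zeta,\zeta'\},\{(0,\pm2)\}\big)\lesssim\mathsf s(\zeta)+\mathsf s(\zeta').\tag{20}$$
For general $d$ it follows that $(\mathcal J\mathcal J')^{1/2}\lesssim\langle d\rangle(\mathsf s(\zeta)+\mathsf s(\zeta')+h)^{1/2}$.

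Pairs with a fast member thus contribute $\tilde O(h^2T_*^{1/2}\mathcal S\mathcal N)=\tilde O(h^c\mathcal N^2)$. Slow pairs with $|d|>h^{-2c}$ contribute $\tilde O(h^2T_*\bar h^{1/2}h^{16c}\mathcal N^2)$, which is smaller. In every remaining pair, (20) places one member within $O(\bar h)$ of $(0,\pm2)$. That member has $k=\pm2$, because $\bar h\ll1/n$.

Let $v^\flat=hb^\flat=\chi(D_x/C\bar h)\pi_2v$, with $C$ large. We have bounded the $V_A$ form on $v-v^\flat$. In the terms containing $v^\flat$, the other factor has $|k|=1$ or $|k|=3$, and all pieces with $|k|=3$ are fast. What remains is
$$\int\big\langle\pi_1v,\ V_A\mathcal Hv^\flat-\mathcal H(V_Av^\flat)\big\rangle dt=\int\langle a,G\rangle\,d\tau.$$
Here $G$ is a constant multiple of $\mathcal M(\mathcal H_0b^\flat)A-\mathcal H_1\mathcal M(b^\flat)A$, and $\mathcal H_l$ is the bounded multiplier obtained from $\mathcal H$ by putting $\xi=l+hD$. Hence $\|\mathbb PG\|\lessapprox\mathcal N$.

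The function $b^\flat$ has $X$-frequency $O(h^{-2c})$. The equation for $\pi_2v$ gives directly
$$\|b^\flat_\tau\|_{L^2_X}\lessapprox\varepsilon h^{-7c}\mathcal N+h^{-2c}\|v\|+h^{-c}\gamma^{-1}\|\tilde f\|_*.$$
Thus $\|G\|_{H^2}+\|G_\tau\|_{H^2}\lessapprox h^{-10c}\mathcal N$. Applying (18) to $(1-\mathbb P)G$, we conclude that
$$\mathcal N^2\lessapprox\mathcal D\mathcal N+h^c\mathcal N^2+\mathcal N\sup\|\mathbb Pa\|.$$
Together with (19), this proves (i). ∎

Fix $\mathbf e=(\mathbf e_1,\mathbf e_2)$, with each $\mathbf e_i$ of the form $hb(X)$ for a fixed Schwartz function $b$, such that $\mathsf Y[\sigma\cdot\mathbf e]=\sigma$ for $\sigma\in\mathbb R^2$. Let $r'=1000(r+4)$.

**Corollary 6.** *Suppose $U+v$ solves (6) up to $O(h^{10})$ and $v(0)=\sigma\cdot\mathbf e+O(h^{10})$, both in $H^{r'}$, with $|\sigma|\le2\delta$. If $|\mathsf Y|\le\delta$ on $[0,\tau_1]\subset[0,\tau_*]$, then on this interval*
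$$|||v|||\lessapprox\delta,\qquad\|v\|_{H^{r+3}}\le h^{3-2c},\qquad|\mathsf Y(\tau)|\le e^{-\Gamma(\tau_1-\tau)}|\mathsf Y(\tau_1)|+\tilde O(h^3).\tag{21}$$

*Proof.* Take the second bound as a bootstrap hypothesis. Then $2U+v$ is admissible, and $\mathcal F\lessapprox h^3$ by Lemma 4. Part (i) gives the first bound, and (14) gives $\|v\|_{H^{r'}}\le1$. Interpolation yields $\|v\|_{H^{r+3}}\lessapprox\delta^{0.999}\ll h^{3-2c}$, which closes the bootstrap. Solving (ii) backward from $\tau_1$ gives the last bound. ∎

The next corollary is stated in the original variables. Let $x_1$ be the position of the line $X=0$ at the final time.

**Corollary 7.** *Let $V$ correspond under (5) to a coefficient admissible on $[0,T_*]$. There is a solution of $z_t+\partial_x\Delta z+Vz_x=0$ on the corresponding time interval such that:*

- *(a) its final value is supported in $|x-x_1|\le n^2$ and has norm at most $n^Ce^{-\Gamma\tau_*}$;*
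- *(b) $|\partial_{x,y}^\alpha z|\le n^{15}\langle(x-x_1)/n^3\rangle^{-r/4}$ for $|\alpha|\le10$;*
- *(c) when $\tau=o(1)$, $|\hat z(0,2n)|\gtrsim1$. Its argument can be prescribed up to $o(1)$.*

*Proof.* Work in the rescaled variables. For a unit vector $e\in\mathbb R^2$, solve the adjoint equation with final value defined by
$$\langle z(T_*),v\rangle=e^{-\Gamma\tau_*}\,e\cdot\mathsf Y_{T_*}[\chi(h^2x)v].$$
This gives (a). The cutoff changes $\mathsf Y$ by $O(h^\infty)|||v|||$. Parts (i) and (ii), Gronwall's inequality and duality give
$$\langle z(t),v\rangle=e^{-\Gamma\tau}\big(e\cdot\mathsf Y_t[v]+\tilde O(h^c)|||v|||\big).\tag{22}$$
So $\|z\|_{H^{-r}}\lesssim h^{-1/2}$, and (14) gives $\|z\|_{H^r}\lessapprox h^{-7/4}$.

Let $\varrho=\langle h^3x\rangle$. By weighted interpolation, $\|\varrho^{(r-1)/2}\nabla z\|\lesssim\|\varrho^{r/2}z\|+\|z\|_{H^r}$. The weighted $L^2$ identity then gives
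$$\big|\tfrac d{dt}\|\varrho^{r/2}z\|^2\big|\lesssim\gamma h^{1/20}\|\varrho^{r/2}z\|^2+\|z\|^2_{H^r}.$$
Hence $\|\varrho^{r/2}z\|\lessapprox h^{-3}$. Interpolation gives $\|\varrho^{r/4}z\|_{H^{r/2}}\lessapprox h^{-3}$, and Sobolev embedding and rescaling give (b).

Let $b_0\in\mathbb R^2$ be a constant unit vector, viewed as a function of $y$. Then $\frac d{dt}\langle z,hb_0\rangle=\langle z,hV_xb_0\rangle$. The function $-hV_xb_0$ has triple norm $O(\gamma)$. Up to $O(\gamma h^c)$, its $b$ component vanishes and its $\mathbb Pa$ component is $-i\gamma\mathbb P\mathcal M(b_0)A^0$. By (9) and $\dot{\mathbf q}=\Gamma^2\mathbf p$, its value of $\mathsf Y$ is $\gamma\Gamma^2\mathbf p(b_0)+O(\gamma h^c)$. Integrating and using (22),
$$\langle z(t),hb_0\rangle=\Gamma\,e\cdot\mathbf p(b_0)+o(1)\qquad\text{when }\tau=o(1).$$
The map $b_0\mapsto\mathbf p(b_0)$ is invertible by Lemma 3(c). Since $(nh)^{-1}\ge1$, part (c) follows by choosing $e$. ∎

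## 4. The chain of amplifiers

We return to (1). Fix $G_0\in C_c^\infty(\Sigma)$. Choose large integers $K_1,K_2,r,K_3,n_1$, **in this order**, and put
$$n_{j+1}=n_j^{K_2},\qquad M_j=n_j^{2K_1},\qquad R_j=M_j^{3/2},\qquad\eta_j=n_j^{-K_3},\qquad t_j=n_j^{5\nu/2-3}\log^2n_j.$$
The time $t_j$ corresponds to $T_*$ at level $n=n_j$. It tends to zero because $\nu<6/5$. This is the source of the restriction $s<3/10$.

Let $U_j$ and $\mathbf e^j$ be $U$ and $\mathbf e$ transformed by (5), with $x_0$ chosen so that $U_j(t_j)$ is centered at $x=R_j$. Write $\delta_j$ for $\delta$ at this level. Note that $\|U_j(0)\|\lesssim n_j^{-s_*}$ and $\|U_j(0)\|_{H^1}\lesssim n_j^{1-s_*}$.

We use the following terminology at level $j$.

- A quantity is *negligible* if it is $O(n_j^{-C})$ for every $C$.
- $\mathcal O(\eta_j^a)$ denotes a bound $n_j^C\eta_j^a$. Here $C$ may depend on $K_1$, $K_2$ and the Sobolev index in use, but not otherwise on $r$, and not on $K_3$.
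- A function is *tame* if its $H^k$ norm is at most $C_kn_j^{C(k+1)}$ for all $k$, with $C=C(K_1,K_2)$.

A tame function has polynomially bounded frequencies, up to a negligible error. So for tame functions, an $\mathcal O(\eta_j^a)$ bound in $L^2$ of a region implies the same bound in each fixed $H^k$ on the region shrunk by one unit. All constants below are uniform in $j$, in the number of levels and in the parameters $\sigma$.

### 4.1. Messengers

Fix $j\ge2$. Write $N=n_j$, $n=n_{j-1}$, $h=N^{-\nu}$, and drop the index from $M,R,\eta$. Identifying $\mathbb R^2$ with $\mathbb C$, choose $\kappa\in C_c^\infty(\mathbb R;\mathbb C)$ so that
$$\mathcal R(g)=\iint\lambda^2\kappa(\lambda)e^{i\lambda X}\overline{g(X)}\,dX\,d\lambda\quad\text{satisfies}\quad\mathcal R(g_1)=1,\ \ \mathcal R(g_2)=i.\tag{23}$$
This is possible because $g_1,g_2$ are linearly independent over $\mathbb C$.

Put $\Omega=M^3h\lambda/4$, and let $\xi_k(\lambda)$ be the real root of $\xi^3+k^2\xi=\Omega$. Let $l_1=M$ and $l_2=M+2N+2n$. Set
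$$f_{l_1}=\kappa\,e^{iR(\xi_{M+2N}-\xi_M)},$$
and let $f_{l_2}$ be a fixed real cutoff equal to $1$ on $\operatorname{supp}\kappa$. With $\bar t=t_j+2R/M^2$, define the free wave
$$\phi=2\operatorname{Re}\,(Mh)^{1/2}\sum_{l\in\{l_1,l_2\}}\int e^{i(\Omega(t-\bar t)+\xi_lx+ly)}f_l(\lambda)\,d\lambda.$$
Plancherel's theorem gives $\|\phi(t)\|\lesssim1$ and $\|\phi\|_{L^\infty_xL^2_{t,y}}\lesssim M^{-1}$. By nonstationary phase, $\phi$ is negligible and rapidly decreasing outside
$$|x+M^2(t-\bar t)|\le\tfrac1{100}\big(R+M^2|t-\bar t|\big).\tag{24}$$

For $0\le t\le t_j$ put
$$\Theta_j(t)=\eta\phi(t)-\eta^2\int_{t_j}^te^{-(t-t')\partial_x\Delta}\partial_x(\phi^2)(t')\,dt'.$$
This function is Schwartz and band-limited, and it solves (1) up to $\mathcal O(\eta^3)$. It is negligible for $x\le3R/2$. This follows from (24) and nonstationary phase, since every group velocity points to the right when time runs backward. Set $\Theta_1=0$.

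### 4.2. Removing the higher levels

Given $J$ and $\sigma=(\sigma_1,\dots,\sigma_J)$ with $|\sigma_j|\le2\delta_j$, let $u$ be the global smooth solution with
$$u(0)=G_0+\sum_{j=1}^JG_j,\qquad G_j=U_j(0)+\sigma_j\cdot\mathbf e^j+\Theta_j(0).\tag{25}$$
Let $\chi_j(x)$ be a smooth step, equal to $1$ for $x\le R_j/2$ and to $0$ for $x\ge R_j/2+1$. Let $\Pi_j$ be a smooth frequency cutoff at scale $M_j^{3C_0}$, equal to $1$ for $|\zeta|\le2M_j^{3C_0}$. Define
$$u_{J+1}=u,\qquad u_{j-1}=\chi_j\Pi_ju_j\quad(2\le j\le J+1).$$
For $j\le J$ the function $u_j$ is tame.

**Lemma 8.** *The following hold on $[0,T]$, with $G_{J+1}=0$.*

- *(a) $u_j$ solves (1) up to $\mathcal O(\eta_{j+1})$, and $u_j(0)=\sum_{i\le j}G_i+\mathcal O(\eta_{j+1})$.*
- *(b) $u_j$ is $(n_j^{2C_0},\{0,R_j\},\mathcal O(\eta_j))$-confined and $(M_j^{3C_0},\{0\},\mathcal O(\eta_j^5))$-confined.*
- *(c) $u_{j-1}$ solves (1) up to $F_j+\mathcal O(\eta_j^5)$, with $F_j$ supported in $R_j/2\le x\le R_j/2+1$. For $a\in\{1,2\}$, $F_j=\mathcal O(\eta_j^a)$ whenever $u_j=\mathcal O(\eta_j^a)$ in the gap $|x-R_j/2|\le R_j/4$.*

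*Proof.* We use downward induction. Part (a) is trivial for $j=J+1$. Assume (a) at level $j$. Its errors are at most $\eta_j^6$ in $H^1$ when $K_2,K_3$ are large.

The blocks $G_i$ with $i<j$ are negligible beyond frequency $n_j$ and beyond distance $n_j$ from $0$. The function $G_j-\Theta_j(0)$ is negligible beyond frequency $n_j^2$ and beyond distance $n_j^2$ from $R_j$. The function $\Theta_j(0)$ is $\mathcal O(\eta_j)$, and it is negligible beyond frequency or distance $M_j^3$. Lemma 2, applied with $N=n_j^2$ and with $N=M_j^3$, gives (b).

By the second confinement, $\Pi_ju_j=u_j+\mathcal O(\eta_j^5)$ in $H^1$, and $\Pi_ju_j$ solves (1) up to $\mathcal O(\eta_j^5)$. Multiplication by $\chi_j$ adds only terms supported in its transition region, which gives (c). The first confinement shows that $u_j=\mathcal O(\eta_j)$ in the gap. Since $\chi_jG_j$ is negligible, (a) follows at level $j-1$. ∎

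For $j\le J$, it follows that $d_j=(1-\chi_j)u_j$ solves (1) up to $\mathcal O(\eta_j)$, with
$$d_j(0)=U_j(0)+\sigma_j\cdot\mathbf e^j+\mathcal O(\eta_j).$$
The mass and energy identities give $\|d_j\|\lesssim n_j^{-s_*}$ and $\|d_j\|_{H^1}\lesssim n_j^{1-s_*}$ on $[0,T]$. In $H^1$ we also have $u_j-u_{j-1}=d_j+\mathcal O(\eta_j^5)$ and $u-u_J=\mathcal O(\eta_{J+1})$. Therefore
$$\|u-u_j\|_{C([0,T];H^{s'})}\lesssim n_{j+1}^{s'-s_*}\qquad(0\le s'<s_*).\tag{26}$$

For $K_3$ large, Corollary 6 applies to the rescaling of $d_j-U_j$. Let $\mathsf Y_j(t)$, $0\le t\le t_j$, be its unstable coordinate. It depends continuously on $(t,\sigma)$. Call $\sigma$ *good at level $j$* if $\sup_{[0,t_j]}|\mathsf Y_j|\le\delta_j$.

## 5. Transmission between levels

In this section a prime on a function refers to a second parameter $\sigma'$.

**Proposition 9.** *Let $2\le j\le J$. Suppose $\sigma_i=\sigma_i'$ for $i<j$, and that both parameters are good at levels $j$ and $j-1$. Then $|\mathsf Y_j(t_j)-\mathsf Y_j'(t_j)|<\delta_j/2$.*

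*Proof.* Use the notation of §4.1, and put
$$E=\{0,R\},\qquad t^+=t_j+M^{-1/4},\qquad I=[t_j,t^+].$$
Exponents written as $N^C$ in this proof are absolute. Choosing $K_1$ large therefore makes $N^C$ smaller than any required positive power of $M$.

**Step 1: separating the messenger.** We use the following observation twice. Let $a\in\{2,3\}$. Suppose $\Theta$ is tame, is $\mathcal O(\eta)$, is negligible for $|x|\le3R/2$, and solves (1) up to $\mathcal O(\eta^a)$. If $Q=u_j-\Theta$ is initially $(N^C,E,\mathcal O(\eta^a))$-confined, then it remains so with a larger $C$, and it solves (1) up to $\mathcal O(\eta^a)$.

Indeed, the forcing for $Q$ is $-2\partial_x(Q\Theta)+\mathcal O(\eta^a)$, which is $\mathcal O(\eta)$. Lemma 2 makes $Q=\mathcal O(\eta)$ away from $E$, so the forcing is in fact $\mathcal O(\eta^2)$. Repeating the argument proves the observation.

Apply it on $[0,t_j]$ with $\Theta=\Theta_j$ and $a=3$. Continue $Q$ over $I$ as an exact solution, which stays confined by Lemma 2. Then truncate $Q$ in frequency and in $x$, changing it by $\mathcal O(\eta^3)$. We obtain a function, still called $Q$, such that:

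- $Q$ solves (1) up to $\mathcal O(\eta^3)$ on $[0,t^+]$;
- $Q$ is supported within $N^C$ of $E$ and has $y$-frequencies at most $N^C$;
- $\|Q\|_{H^k}\le C_kN^{C(k+1)}$ and $|Q_t|\le N^C$;
- $u_j(t_j)=Q(t_j)+\eta\phi(t_j)+\mathcal O(\eta^3)$.

The datum $\sum_{i<j}G_i$ is the same for $\sigma$ and $\sigma'$, and its $H^3$ norm is at most $n^{CK_1}$. Since $t^+\ll n^{-CK_1}$ for $K_2$ large, the corresponding exact solution obeys a comparable bound on $[0,t^+]$. Comparing $\chi_jQ$ and $\chi_jQ'$ with it by the $L^2$ energy estimate gives
$$\chi_j(Q-Q')=\mathcal O(\eta^3).\tag{27}$$

**Step 2: passage and exit.** On $I$ solve
$$\partial_t\psi_1+\partial_x(\Delta\psi_1+2Q\psi_1)=0,\qquad\partial_t\psi_2+\partial_x(\Delta\psi_2+2Q\psi_2+\psi_1^2)=0,$$
with $\psi_1(t_j)=\chi(x/3R)\phi(t_j)$ and $\psi_2(t_j)=0$. The cutoff changes $\phi(t_j)$ negligibly.

For a suitable $\Lambda=N^C$ and any $k\in\mathbb Z$, the linear energy estimate in the norm $\|\langle\nabla/\Lambda\rangle^k\cdot\|$ has growth rate $C_kN^C$. Since $N^C|I|\ll1$, both functions are tame and $\|\psi_2\|\lesssim M^4$. The $L^2$ difference estimate gives
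$$u_j=Q+\eta\psi_1+\eta^2\psi_2+\mathcal O(\eta^3)\quad\text{on }I.\tag{28}$$

The same energy estimates hold for $v=e^{x/R}\psi_1$, because the conjugated linear symbol has real part $-(3\xi^2+k^2)/R+R^{-3}$. Initially $v$ has $y$-frequencies of size at least $M$. The estimates with negative indices therefore show that $P_{\le M^{0.9}}v$ is negligible. Hence, up to a negligible term,
$$\tfrac d{dt}\|v\|^2\le-\tfrac2R\|\nabla v\|^2+N^C\|v\|^2\le-M^{0.3}\|v\|^2.$$
So $e^{x/R}\psi_1(t^+)$ is negligible, and it remains so under the free flow. Apply Step 1 on $[t^+,T]$ with $a=2$, taking for $\Theta$ the free evolution of $\eta\psi_1(t^+)$. By Lemma 8(c),
$$F_j=\mathcal O(\eta^2)\quad\text{on }[t^+,T].\tag{29}$$

**Step 3: an upper bound for the signal.** Both parameters are good at level $j-1$, so $V=d_{j-1}+d_{j-1}'$ is admissible by Corollary 6. Let $z$ be given by Corollary 7 on $[0,t_{j-1}]$. For $K_2$ large, part (b) of that corollary and the equation give
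$$|\partial_{x,y}^\alpha z|+|\partial_tz_x|\le N^{1/4}\langle x\rangle^{-4}\quad(|\alpha|\le10),\qquad\|z\|_{H^1(|x|\ge R/4)}\le N^{-r}.\tag{30}$$
Also $\frac d{dt}\int e^{-x}z^2\ge-n^C\int e^{-x}z^2$. Given the support of its final value, $z$ and $z_x$ are therefore negligible for $x\le\frac34R_{j-1}$.

Put $w=u_{j-1}-u_{j-1}'$. Outside that left region, the coefficient $u_{j-1}+u_{j-1}'$ in the equation for $w$ equals $V$. By (29) and (30),
$$\tfrac d{dt}\langle w,z\rangle=\langle F_j-F_j',z\rangle+\mathcal O(\eta^5)=O(\eta^2M^{-10})\quad\text{on }[t^+,t_{j-1}].$$
Here we choose $r$ large, which is allowed because the exponent implicit in the $L^2$ bound (29) does not depend on $r$. The final value of $\langle w,z\rangle$ is negligible by Corollary 7(a). Hence $\langle w,z\rangle(t^+)=O(\eta^2M^{-10})$.

Insert (28) into this pairing. The term $Q-Q'$ is controlled by (27). The terms $\psi_1,\psi_1'$ are negligible by Step 2. Thus $\langle\psi_2-\psi_2',z\rangle(t^+)=O(M^{-10})$. On $I$,
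$$\tfrac d{dt}\langle\psi_2,z\rangle=\langle\psi_1^2+(2Q-V)\psi_2,\ z_x\rangle.$$
We have $2Q-V=\mathcal O(\eta)$ for $\frac34R_{j-1}\le x\le R/4$, and $z_x$ is small elsewhere. The same holds with primes. Therefore
$$\mathcal I:=\int_I\int_\Sigma\big(\psi_1^2-(\psi_1')^2\big)z_x=O(M^{-10}).\tag{31}$$

**Step 4: Born approximation.** Put
$$\varpi=\langle x\rangle^{-1}+\langle x-R\rangle^{-1},\qquad\mathcal KF=\int_{t_j}^te^{-(t-t')\partial_x\Delta}\partial_xF\,dt'.$$
The kernel of $\xi/(3\xi^2+k^2)$ has $L^1$ norm $O(1/|k|)$. So for functions with $y$-frequencies of size at least $M/2$, estimate (2) gives
$$\|\varpi\mathcal KF\|_{L^2(I\times\Sigma)}\lesssim M^{-1}\|F/\varpi\|_{L^2(I\times\Sigma)}.$$
Since $|Q|\le N^C\varpi^2$, the iterate $(-2\mathcal KQ)^i\phi$ is $O(N^CM^{-1-i})$ in the $\varpi$-weighted norm for $i\le3$. An $x$-derivative costs at most $M$. Estimating the remainder after $i=3$ by the $L^2$ energy inequality gives, in this norm,
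$$\psi_1=\phi-2\mathcal K(Q\phi)+O(N^CM^{-3}).$$

Define $w_0$ by $w_0(x-R,y)=(1-\chi_j)(Q-Q')(t_j)$. Let $z_0$ be $\chi(4x/R)z(t_j)$ with its $y$-frequencies above $M^{1/2}$ removed. By (27) and (30), replacing $Q-Q'$ and $z_x$ by $w_0(x-R,y)$ and $\partial_xz_0$ changes each by $O(N^CM^{-1/4}\varpi^2)$. Hence
$$\mathcal I=-4\iint\phi\;\mathcal K\big(w_0(\cdot-R)\phi\big)\,\partial_xz_0+O(N^CM^{-13/4}).$$
By (24), we may integrate over all $t\in\mathbb R$ and start $\mathcal K$ at $-\infty$, with negligible error.

**Step 5: computing the signal.** Apply $\mathcal K$ to $e^{i(\Omega t+ky)}F(x)$, where $F$ is supported near $R$. For $x\le R/2$, the residue at $\xi_k$ gives
$$\frac{i\xi_k}{3\xi_k^2+k^2}\,\hat F(\xi_k)\,e^{i(\Omega t+\xi_kx+ky)}.$$
The other two roots have imaginary parts of size at least $|k|$ and contribute negligibly. Plancherel's theorem in $t$ now shows that, up to $O(N^CM^{-13/4})$, $\mathcal I$ equals
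$$\frac{64\pi}{M^2}\operatorname{Re}\sum_{l,l',k}\int f_l\overline{f_{l'}}\,e^{-iR(\xi_k-\xi_l)}\,\frac{\xi_k(\xi_{l'}-\xi_k)}{3\xi_k^2+k^2}\,\hat w_0(\xi_k-\xi_l,k-l)\,\hat z_0(\xi_{l'}-\xi_k,l'-k)\,d\lambda.$$
Here $l,l'\in\{l_1,l_2\}$ and $|k-M|\le N^C$. The phase of a term is $R\Psi$, where
$$\Psi=\iota\,(\xi_{M+2N}-\xi_M)-(\xi_k-\xi_l),\qquad\iota=\mathbf 1_{l=l_1}-\mathbf 1_{l'=l_1}.$$
The rest of its integrand is $O(N^C/M)$ in $C^1_\lambda$. In this range of $k$,
$$\partial_k\partial_\lambda\xi_k=-\tfrac h2(1+o(1)),\qquad\partial_k^2\partial_\lambda\xi_k=\tfrac{3h}{2M}(1+o(1)).$$
There are four cases.

- If $k-l\ne2N\iota$, then $|\Psi_\lambda|\gtrsim h$ and $|\Psi_{\lambda\lambda}|\le N^C$.
- If $\iota=-1$ and $k-l=-2N$, then $\Psi=\xi_{M+2N+2n}-\xi_{M+2n}-\xi_{M+2N}+\xi_M$. So $|\Psi_\lambda|\sim Nnh/M$ and $|\Psi_{\lambda\lambda}|\le N^C/M$.
- If $\iota=0$ and $k=l$, then $l'=k$ and the term vanishes.
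- If $\iota=1$ and $k-l=2N$, then $\Psi=0$.

In the first two cases one integration by parts gains $N^CM/R=N^CM^{-1/2}$. Only the last term survives. In that term,
$$\xi_k-\xi_l=-Nh\big(\lambda+O_{C^1}(h^2)\big),\qquad\frac{\xi_k(\xi_{l'}-\xi_k)}{3\xi_k^2+k^2}=-\frac{nh^2}{4M}\big(\lambda^2+O(h^2)\big).$$
By (30), $\hat z_0(\xi_{l'}-\xi_k,2n)=\hat z_0(0,2n)+O(h^{1/2})$.

Let $b$ be the envelope of the rescaled difference $d_j-d_j'$ at time $t_j$. Up to $\mathcal O(\eta^3)$ in $L^2_\lambda$,
$$\hat w_0(-Nh\lambda,2N)=\tfrac N2\int e^{i\lambda X}\overline{b(X)}\,dX.$$
Since $\|b\|_{H^{-1/2}}\lessapprox\delta_j$, a change of variable in $\lambda$ gives
$$\mathcal I=-\frac{8\pi Nnh^2}{M^3}\operatorname{Re}\Big[\hat z_0(0,2n)\big(\mathcal R(b)+o(\delta_j)\big)\Big]+O(N^CM^{-13/4}).\tag{32}$$

Both parameters are good at level $j$, so (21) gives $|\sigma_j|+|\sigma_j'|\lessapprox h^3$. Apply Proposition 5(iii) to the rescaled difference, for which $\mathcal D\lessapprox h^3$ and $\mathcal N\lessapprox\delta_j$. With (23) this gives
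$$|\mathcal R(b)|=|\mathsf Y_j(t_j)-\mathsf Y_j'(t_j)|+o(\delta_j).$$
Suppose the proposition fails. The time $t_j$ corresponds to $\tau=o(1)$ at level $j-1$. By Corollary 7(c) we can therefore choose $z$ so that $\hat z_0(0,2n)\mathcal R(b)$ has argument $o(1)$ and modulus $\gtrsim\delta_j$. Then (32) gives $|\mathcal I|\gtrsim N^{-6}M^{-3}$, which contradicts (31). ∎

## 6. Proof of Theorem 1

Fix $J\ge2$.

**A parameter that is good at every level.** Let $t_j(\sigma)$ be the first $t\in[0,t_j]$ at which
$$\max_{[0,t]}|\mathsf Y_j|+\frac{\delta_jt}{2t_j}\ge\delta_j,$$
and let $t_j(\sigma)=t_j$ if there is none. The left side is continuous and strictly increasing in $t$, so $t_j(\sigma)$ is continuous in $\sigma$. Put $\Phi_j(\sigma)=\mathsf Y_j(t_j(\sigma))$.

If $|\sigma_j|=2\delta_j$, then $t_j(\sigma)=0$ and $\Phi_j\cdot\sigma_j>0$. Apply Brouwer's theorem to $\sigma\mapsto\sigma-\Phi(\sigma)$ followed by the nearest-point projection onto the product of discs. By the boundary inequality, the fixed point is a zero of $\Phi$.

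At this zero, (21) gives $|\mathsf Y_j|=o(\delta_j)$ on $[0,t_j(\sigma)]$. Hence $t_j(\sigma)=t_j$, and
$$\sup|\mathsf Y_j|=o(\delta_j),\qquad\mathsf Y_j(t_j)=0\qquad(1\le j\le J).$$

**A second parameter.** Keep $\sigma_1,\dots,\sigma_{J-1}$ fixed and move $\sigma_J$ along a segment to the boundary of its disc. Stop at the first parameter $\sigma'$ for which $\max_j\sup|\mathsf Y_j'|/\delta_j=1$. This parameter is good at every level.

At a level attaining the maximum, (21) gives $|\mathsf Y_j'(t_j)|\ge\frac34\delta_j$. Proposition 9 excludes every $j\ge2$, so that level is $j=1$. Since $|\mathsf Y[v]|\lesssim h^{-1/2}\|v\|$, rescaling gives
$$\|u_1(t_1)-u_1'(t_1)\|\gtrsim\delta_1\ge n_1^{-4}.$$
By (26), for $K_2$ large,
$$\|u(t_1)-u'(t_1)\|\gtrsim n_1^{-4},\tag{33}$$
**uniformly in $J$**. The data differ only by $(\sigma_J-\sigma_J')\cdot\mathbf e^J$, which tends to zero in $H^s$ as $J\to\infty$.

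**Passage to the limit.** For fixed $j$, the functions $u_j$ are bounded in $C^1([0,T];H^2)$, uniformly in $J\ge j$ and $\sigma$. By Lemma 8(b), they are $\mathcal O(\eta_j^5)$ outside a bounded region depending only on $j$. Combining this with (26), Rellich's theorem and a diagonal argument, we find a subsequence $J\to\infty$ along which both families converge in $C([0,T];H^s)$.

The limits solve (1) and have the same initial value $u_0$. They differ at time $t_1<T$ by (33). This proves assertion 1.

The datum has the form $u_0=G_0+\sum_{j\ge1}G_j$. It is smooth because each $G_j$ is negligible, with all its derivatives, for $x<R_j/2$. Also $\|u_0-G_0\|_{H^s}\lesssim n_1^{s-s_*}$. Since $G_0\in C_c^\infty$ is arbitrary and $n_1$ can be arbitrarily large, these data are dense.

On $x<R_j/2$ we have $u_j-u_{j-1}=(1-\Pi_j)u_j=\mathcal O(\eta_j^5)$ in $H^{m+1}$ for $j\le J$. These bounds are summable for $K_3$ large. So $u_J$, which has the same limit as $u$, is bounded in $L^\infty H^{m+1}(\{x<a\})$ for each $a$. Interpolation gives assertion 2.

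For $0<\alpha<s_*/(3K_1)$, the data (25) are bounded in $L^2(\langle x\rangle^{2\alpha})$, uniformly in $J$. The weighted energy inequality [BF, (3.6)–(3.10)] then bounds the smooth solutions in $X^\alpha$. These bounds pass to the limit and give assertion 3.

Finally, the two limits are continuous in time and differ at $t_1$, so they differ as distributions. Every nonempty open subset of $H^s$ thus contains a point approached by two sequences of Schwartz data whose solutions have different limits. No continuous extension can exist there. For $s<0$ the same conclusion follows from the case $s=0$. ∎
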